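\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}

\title{Exponential clustering and spectral gap for Laughlin's state\\ on cylinders of any radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Laughlin's function at filling factor $1/p$, fermionic or bosonic, on a cylinder of fixed but arbitrary radius. Its correlation functions converge and cluster exponentially fast, and their limits are analytic in the radius. Outside a discrete set of radii, the one-particle density has the full $p$-fold period. Moreover, for every $p$ and every radius, the untruncated Haldane pseudopotential has a spectral gap above Laughlin's state and a charge gap, uniformly in the particle number.
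\end{abstract}

\tableofcontents

\section{Introduction}

Laughlin's function~\cite{lau} is a model ground state for the fractional Hall effect. On a cylinder it becomes a state of a one-dimensional lattice gas, annihilated by a repulsive interaction $H$ of infinite range, Haldane's pseudopotential~\cite{hal}. Jansen, Lieb and Seiler~\cite{jls} found a renewal process in its expansion. On thin cylinders they deduced that the correlation functions have a periodic limit, which clusters exponentially and is analytic in the radius. Building on~\cite{ajj}, Jansen~\cite{j} obtained the limit, its period and clustering for all radii, without rates. Her paper asks four questions about thick cylinders. Is the correlation length finite? Can there be a phase transition as the radius varies? Does the one-particle density show the period? Does $H$ have a gap?

Schraven and Warzel~\cite{sw} have since made the thin cylinder threshold for exponential clustering explicit, and included states with quasi-holes. Gaps were proven for truncated versions of $H$ at $p=2,3$ in thin geometries~\cite{nwy,wy}, and Shi and Xue~\cite{sx} study the full interaction at $p=3$ on a torus with one short circumference. On the sphere and the plane, the gap at $p=3$ was recently established by means of rotation averages and finite certificates~\cite{oai}; see also~\cite{sk,gao}.

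We answer the first, second and fourth question for all $p$ and all radii, and the third for all radii outside a discrete set. We do not know whether that set is empty. Our constants depend on the radius, so we obtain nothing about the two-dimensional limit. Unlike~\cite{oai,sk,gao}, we also do not bound the gap of $H$ in sectors with quasi-holes.

The results on correlations come from one observation: the generating function of the norms $\|\Psi_N\|^2$ is meromorphic in the whole plane. This forces exponential tails on the renewal process of~\cite{jls}. We get meromorphy from a compact transfer operator, in the spirit of Kunz's work on one-dimensional jellium~\cite{kunz}. The operator is built from the vertex operator representation of~\cite{mr,zm}, which is treated rigorously in~\cite{sw}.

For the gap, the obstacles are the infinite range of $H$ and the fact that quasi-holes cost no energy. We add a local chemical potential, which penalizes quasi-holes and sums to zero at filling $1/p$. We show that a state with little energy and no missing charge in a long window is close to Laughlin's state there. This uses the familiar triangular structure of zero modes in the dominance order~\cite{bh,onds}. The resulting inequality has an additive error, which an induction on length scales removes. The induction joins overlapping projections as in~\cite{fnw,n,kl}, and in addition squares the error at each step.

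The theorems are stated in Sect.~\ref{s:res}. Sects.~\ref{s:lat} and~\ref{s:ren} develop the lattice picture and the renewal structure, and Sect.~\ref{s:cor} treats correlation functions. The gap is proven in Sects.~\ref{s:win} and~\ref{s:gap}.

\section{Main results}\label{s:res}

Fix an integer $p\ge2$ and a radius $R>0$. We take the magnetic length as unit and put $\gamma=1/R$, $q=e^{-\gamma^2/2}$. On $\mathcal Z=\mathbb R\times[0,2\pi R]$, with $z=x+iy$, let
\[
\Psi_N(z_1,\dots,z_N)=\kappa_N\prod_{i<j}\bigl(e^{\gamma z_j}-e^{\gamma z_i}\bigr)^p\prod_j e^{-x_j^2/2}.
\]
The constant $\kappa_N$ is fixed by Eq.~\eqref{amp} below. For $\boldsymbol z,\boldsymbol z'\in\mathcal Z^n$ put
\[
\rho_n^{N,\Lambda}(\boldsymbol z;\boldsymbol z')=\frac{N!}{(N-n)!\,\|\Psi_N\|_\Lambda^2}\int_{\Lambda^{N-n}}\Psi_N(\boldsymbol z,\boldsymbol w)\overline{\Psi_N(\boldsymbol z',\boldsymbol w)}\,d\boldsymbol w .
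\]
As in~\cite{j}, we allow $\Lambda=[a,b]\times[0,2\pi R]$ with $-\infty\le a\le K_0$ and $pN\gamma-K_0\le b\le\infty$. Here $K_0\geq 0$ is fixed and $pN\gamma\ge2K_0+1$.

\begin{theorem}[Exponential convergence and clustering]\label{t:exp}
For all $p$ and $R$ there are constants $c>0$, $K_n<\infty$ and functions $\rho_n$, invariant under the magnetic translation by $p\gamma$, such that for all $N$ and $\Lambda$:
\begin{itemize}
\item[(a)] If all $x_j,x_j'$ lie in $[d,pN\gamma-d]$, then $|\rho_n^{N,\Lambda}(\boldsymbol z;\boldsymbol z')-\rho_n(\boldsymbol z;\boldsymbol z')|\le K_ne^{-cd}$.
\item[(b)] If all points of $\boldsymbol z,\boldsymbol z'$ lie at least $d$ to the left of all points of $\boldsymbol w,\boldsymbol w'$, then
\[
\bigl|\rho_{m+n}^{N,\mathcal Z}(\boldsymbol z,\boldsymbol w;\boldsymbol z',\boldsymbol w')-\rho_m^{N,\mathcal Z}(\boldsymbol z;\boldsymbol z')\,\rho_n^{N,\mathcal Z}(\boldsymbol w;\boldsymbol w')\bigr|\le K_{m+n}e^{-cd}.
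\]
\end{itemize}
\end{theorem}

\begin{theorem}[Analyticity, period of the density]\label{t:an}
The free energy $\lim N^{-1}\log\|\Psi_N\|_{\mathcal Z}^2$ and all $\rho_n(\boldsymbol z;\boldsymbol z')$ are real-analytic in $R\in(0,\infty)$. Every bounded interval contains at most finitely many $R$ for which $p\gamma$ is not the smallest axial period of $\rho_1(z;z)$.
\end{theorem}

Let $\psi_k(z)\propto e^{ik\gamma y}e^{-(x-k\gamma)^2/2}$, $k\in\Z$, be the normalized orbitals, $c_k$ their annihilation operators, and $\hat n_k=c_k^*c_k$. The operators are fermionic for odd $p$ and bosonic for even $p$. On the Fock space over $\LL=\{0,\dots,pN-p\}$, define
\[
H=\sum_{s\in\Z}\sum_{j=0}^{p-1}B_{s,j}^*B_{s,j},\qquad B_{s,j}=\sum_{k,l\in\LL:\ k+l=s}(k-l)^j\,q^{(k-l)^2/2}\,c_lc_k .
\]

\begin{theorem}[Spectral gap and charge gap]\label{t:gap}
For all $p$ and $R$ there is a $\delta>0$ such that, for all $N$,
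\[
H\ \ge\ \delta\Bigl(1-\frac{|\Psi_N\ra\la\Psi_N|}{\|\Psi_N\|^2}\Bigr)
\]
on states with $N$ particles, and $H\ge\delta j$ on states with $N+j$ particles, $j\ge1$.
\end{theorem}

Thus, if $\hat N$ is the number operator, $\Psi_N$ is the unique ground state of $H-\frac\delta2\hat N$ on the whole Fock space, with gap at least $\delta/2$.

Replacing the powers $(k-l)^j$ by Hermite polynomials, or inserting positive coupling constants, changes the quadratic form of $H$ by bounded factors only. For $p=2,3$, $H$ is a multiple of the Hamiltonian of~\cite{j}. For $p\ge4$, the formula printed there adds the different $j$ inside one square. We use the customary sum of squares, on which the uniqueness argument of~\cite{j} rests.

\section{Lattice fermions and bosons}\label{s:lat}

From now on intervals are subsets of $\Z$, ``increasing'' is meant weakly, and $C,c>0$ denote varying constants that depend on $p$ and $\gamma$ only. A \emph{configuration} is a finite multiset of sites. Configurations label the occupation number basis, and functions of them are diagonal operators. Ordering creation operators from left to right makes Fock space a tensor product over sites. For $m\in\Z^k$ let $c_m=c_{m_k}\cdots c_{m_1}$ and $|m|^2=\sum m_i^2$. A $k$-particle vector $\Phi$ has amplitudes $\Phi(m)=\la 0|c_m\Phi\ra$.

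\paragraph{Dominance and rods}
For increasing $\mu\in\Z^k$, write $m\preceq\mu$ if the sum of any $j$ entries of $m$ is at least $\mu_1+\dots+\mu_j$, with equality for $j=k$. Then $\sum F(m_i)\le\sum F(\mu_i)$ for convex $F$, and $\eta\cdot m\le\eta\cdot\mu$ for increasing $\eta\in\mathbb R^k$. If $m$ is increasing, the choice $\eta=m$ gives
\begin{equation}\label{dom}
|\mu|^2-|m|^2\ge|\mu-m|^2 .
\end{equation}
Let $\tau^a=(a,a+p,\dots,a+p(k-1))$ and $\mathcal V=\prod_{i<j\le k}(Z_j-Z_i)$, and write $\mathcal V^p=\sum_m b(m)Z^m$. With the choice of $\kappa_k$ made in~\cite{j},
\begin{equation}\label{amp}
\Psi_k(m)=b(m)\,q^{|\tau^0|^2-|m|^2}.
\end{equation}
For $b-a=pk$, let $\Psi_{ab}$ be $\Psi_k$ translated by $a$, viewed as a state of the sites $[a,b)$. Let $\hat\Psi_{ab}$ be its normalization, and let $\pi_{ab}=|\hat\Psi_{ab}\ra\la\hat\Psi_{ab}|$ act on those sites.

In a given configuration, call $[a,b)$ \emph{admissible} if it contains exactly $(b-a)/p$ particles and their positions satisfy $m\preceq\tau^a$. The $j$ smallest positions add up to $\tau^a_1+\dots+\tau^a_j$ exactly when $r=a+pj$ splits $[a,b)$ into two admissible intervals. Such an $r$ is a \emph{renewal point}. A \emph{rod} is a nonempty admissible interval without interior renewal points. A rod is determined by either of its endpoints, and each admissible interval splits uniquely into rods. We use the following \emph{product rule} (\cite{fgil}, \cite[Lemma 3]{jls}, \cite[Sect.~4.1]{j}): $\Psi_{ab}$ is supported on configurations in which $[a,b)$ is admissible, and its part with a renewal point at $r$ is $\Psi_{ar}\otimes\Psi_{rb}$.

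\paragraph{The Hamiltonian}
Let $\phi(Z)=\sum_{m\in\Z^k}q^{|m|^2}Z^mc_m\Phi$. With $m''=(m_3,\dots,m_k)$,
\begin{equation}\label{jet}
(Z_1\partial_1)^j\phi\big|_{Z_1=Z_2}=\sum_{s,m''}q^{s^2/2+|m''|^2}Z_2^s\,(Z'')^{m''}\;2^{-j}\sum_{i\le j}\binom ji s^{j-i}\,c_{m''}B_{s,i}\Phi .
\end{equation}
So a $k$-particle vector is in $\ker H$ if and only if $\mathcal V^p$ divides $\phi$. Comparing degrees, the kernel is $\mathbb C\Psi_N$ for $k=N$ and trivial for $k>N$.

Write $H=\sum_xh_x$, where $h_x$ collects the terms with $s\in\{2x,2x+1\}$.

\begin{lemma}\label{l:stab}
$\hat n_x^2\le C+C\sum_ye^{-|x-y|}h_y$.
\end{lemma}

\begin{proof}
Only bosons need an argument. Let $a_\theta=\sum_yq^{(y-x)^2}e^{i(y-x)\theta}c_y$. The commutators $[a_\theta,a_{\theta'}^*]$ are bounded scalars. Hence, for $a=a_\theta$, $b=a_{\theta'}$ and $\|\Phi\|=1$,
\[
\|ab\Phi\|^2\le\|a^*a\Phi\|\,\|b^*b\Phi\|+C\|a\Phi\|\,\|b\Phi\|\le C\bigl(1+\|a^2\Phi\|^2+\|b^2\Phi\|^2\bigr).
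\]
The average of $a_\theta a_{\theta'}$ over both angles is $c_x^2$. By Parseval's identity, the average of $\|a_\theta^2\Phi\|^2$ is $\sum_sq^{(s-2x)^2}\|B_{s,0}\Phi\|^2$. Finally, $\hat n_x^2\le1+2(c_x^*)^2c_x^2$.
\end{proof}

\section{Renewal structure}\label{s:ren}

\subsection{A compact transfer operator}

Let $C_k=\|\Psi_k\|^2$, $C_0=1$, and let $\alpha_k$ be the squared norm of the part of $\Psi_k$ consisting of a single rod. Then $\alpha_1=1$. By the product rule,
\[
\mathcal C(t):=\sum_{k\ge0}C_kt^k=\frac1{1-\mathcal A(t)},\qquad\mathcal A(t):=\sum_{k\ge1}\alpha_kt^k .
\]

\begin{prop}\label{p:mer}
$\mathcal C$ converges near $0$ and extends meromorphically to $\mathbb C$.
\end{prop}

\begin{proof}
Grade the polynomials in $\xi_1,\xi_2,\dots$ by $\deg\xi_n=n$, and give them the Bargmann inner product. Let $\mathcal H_\nu$ be the finite-dimensional subspace of degree $\nu$. With $v_n=\sqrt{p/n}$, set
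\[
V(Z)F(\xi)=\exp\Bigl(\sum_nv_nZ^n\xi_n\Bigr)\,F\bigl((\xi_n-v_nZ^{-n})_n\bigr).
\]
The block of $V(Z)$ from $\mathcal H_\nu$ to $\mathcal H_{\nu'}$ is $Z^{\nu'-\nu}V_{\nu'\nu}$, with a real matrix $V_{\nu'\nu}$. The constant term in $\xi$ of $V(Z_k)\cdots V(Z_1)1$ is $\prod_{i<j}(1-Z_i/Z_j)^p$. So for $m\preceq\tau^0$,
\[
b(m)=V_{\nu_k\nu_{k-1}}\cdots V_{\nu_1\nu_0},\qquad\nu_j=\sum_{i\le j}\bigl(m_i-p(i-1)\bigr)\ge0,\quad\nu_0=\nu_k=0 .
\]
For $0<s<1$, the operator $s^{\deg}V(1)s^{\deg}$ is a tensor product over $n$, with Bargmann kernels $\exp(s^nv_n\xi-s^nv_n\bar\eta+s^{2n}\xi\bar\eta)$. Gaussian integration gives
\begin{equation}\label{hs}
\sum_{\nu,\nu'}s^{2\nu+2\nu'}\|V_{\nu'\nu}\|_{\rm HS}^2=\prod_{n\ge1}\frac1{1-s^{4n}}\exp\Bigl(\frac{2v_n^2s^{2n}}{1+s^{2n}}\Bigr)<\infty .
\end{equation}

Now let $m$ be increasing. Put $\nu_{-1}=0$ and $\sigma_j=\nu_{j+1}-2\nu_j+\nu_{j-1}$, so that $m_{j+1}-m_j=p+\sigma_j$ for $1\le j<k$. Summation by parts gives $|\tau^0|^2-|m|^2=\sum_j\nu_j(2p+\sigma_j)$. Let $\varrho_j=\#\{i\le j:m_i=m_j\}$. The product of the $\varrho_j$ is the product of the factorials of the occupation numbers, so
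\begin{equation}\label{ck}
C_k=\sum_{m\preceq\tau^0\text{ increasing}}b(m)^2\prod_{j=0}^{k-1}\frac{q^{2\nu_j(2p+\sigma_j)}}{\varrho_{j+1}} .
\end{equation}
With $\varrho=\varrho_j$ we have $0\le\nu_{j-\varrho}=\varrho\nu_{j-1}-(\varrho-1)\nu_j-p\varrho(\varrho-1)/2$. Hence $\varrho_j\le1+\nu_{j-1}$.

Take one copy of $\mathcal H_\nu\otimes\mathcal H_\nu$ for each label $(\nu_-,\nu,\varrho)$ with $\nu_-,\nu\ge0$ and $1\le\varrho\le1+\nu_-$. On their direct sum define $T$ as follows. Whenever $\sigma=\nu_+-2\nu+\nu_-\ge-p$, it has the block
\[
\frac1{\varrho'}\,q^{2\nu(2p+\sigma)+\sigma/2}\;V_{\nu_+\nu}\otimes V_{\nu_+\nu}
\]
from $(\nu_-,\nu,\varrho)$ to $(\nu,\nu_+,\varrho')$, provided the latter is a label. Here $\varrho'=\varrho+1$ if $\sigma=-p$, and $\varrho'=1$ otherwise. The exponent of $q$ is at least $(\nu_-+\nu+\nu_+)/2$. By~\eqref{hs} with $s$ close to $1$, $T$ is Hilbert--Schmidt.

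Since $\sum_{j<k}\sigma_j=-\nu_{k-1}$, Eq.~\eqref{ck} reads $C_k=\la\zeta',T^k\zeta\ra$. Here $\zeta$ is the unit vector with label $(0,0,1)$, and $\zeta'$ has the square-summable components $q^{\nu_-/2}$ at the labels $(\nu_-,0,\varrho)$. Thus $\mathcal C(t)=\la\zeta',(1-tT)^{-1}\zeta\ra$, which is meromorphic because $T$ is compact.
\end{proof}

It follows that $\mathcal A=1-1/\mathcal C$ is meromorphic too. Let $t_*$ be its radius of convergence. If $t_*<\infty$, then $t_*$ is a singularity by Pringsheim's theorem, hence a pole. In either case $\mathcal A(t)\to\infty$ as $t\uparrow t_*$. So $\mathcal A(t_0)=1$ for some $t_0$ with
\[
0<t_0<t_* .
\]
As $\alpha_1>0$, the point $t_0$ is the only zero of $1-\mathcal A$ in $|t|\le t_0$, and it is simple. Therefore
\begin{equation}\label{ren}
\alpha_kt_0^k\le Ce^{-ck},\qquad u_k:=C_kt_0^k=u_\infty+O(e^{-ck}),\qquad u_\infty=\frac1{t_0\mathcal A'(t_0)} .
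\end{equation}
In particular $c\le u_k\le C$. In the state $\hat\Psi_{ab}$, a given interval of length $pk$ is one of the rods of $[a,b)$ with probability at most $C\alpha_kt_0^k$. Consequently, uniformly in $a\le x<b$,
\begin{equation}\label{tail}
\mathbb P\bigl(\text{the rod of $[a,b)$ containing $x$ is longer than }d\bigr)\le Ce^{-cd}.
\end{equation}

\subsection{Local projections}

Consider a window $W=[x,y]$ and a \emph{margin} $d\ge p$, with $y-x\ge10d$.

\begin{lemma}\label{l:uni}
In any configuration there is at most one chain of adjacent rods such that the first contains $x$, the last contains $y$, and these two have length at most $d$.
\end{lemma}

\begin{proof}
Let a chain cover $[a,b)$, with first rod $[a,r)$ and last rod $[r',b)$. Let $j(v)$ be the number of particles at sites $<v$. We first claim $j(x+d)<j(y-d)$. Otherwise all particles of $[r,r')$ lie within $d$ of its ends. By admissibility, at most $1+2d/p$ of them lie at each end. This gives $r'-r\le6d$, whereas $r'-r\ge8d$.

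Define $\nu_j$ as above from the whole configuration, in increasing order. Admissibility of $[a,b)$ says that, on $[j(a),j(b)]$, $\nu$ lies above an affine function $F$ of slope $a-pj(a)$. Equality holds at $j$ exactly when $a-pj(a)+pj$ is a renewal point.

Let $\tilde F$ belong to a second chain. At $j(r)$ and $j(r')$ we have $F=\nu\ge\tilde F$. Hence $F\ge\tilde F$ on $[j(x+d),j(y-d)]$, and by symmetry $F=\tilde F$. So $r$ is a renewal point of both chains. Since a rod is determined by either endpoint, the chains coincide.
\end{proof}

Let $\Ss=[0,pN)$. Let $\chi_r$ be the indicator that some rod $[a,r)$ of length at most $d$ contains $x$. Let $\chi'_{r'}$ be the indicator that some rod $[r',b)$ of length at most $d$ contains $y$. Define
\[
P_W=\sum_{r\le r',\ r'-r\in p\Z}\chi_r\,\pi_{rr'}\,\chi'_{r'},
\]
with three boundary conventions. If $x<0$, only $r=0$ occurs and $\chi_r=1$. If $y\ge pN$, only $r'=pN$ occurs and $\chi'_{r'}=1$. If $W$ misses $\Ss$, then $P_W=1$.

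There are at most $d^2$ terms. They are projections supported on disjoint sets of configurations: in the bulk by Lemma~\ref{l:uni}, and at the boundary because one renewal point is prescribed. So $P_W$ is an orthogonal projection. It involves only sites within $d$ of $W$, moves particles only within $W\cap\LL$, and conserves their number and the sum of their positions.

Say that $[a,b)$ \emph{fits} $W$ if it contains $W\cap\Ss$, with $a=0$ in case $x<0$ and $b=pN$ in case $y\ge pN$. The part of $\hat\Psi_{ab}$ with no rod longer than $d$ at $x$ or $y$ then lies in the range of $P_W$. By~\eqref{tail},
\begin{equation}\label{fit}
\|(1-P_W)\pi_{ab}\|\le Ce^{-cd}.
\end{equation}
Hence, if $W^+$ has margin $d^+$ and extends $W$ by more than $d^+$ on both sides,
\begin{equation}\label{nest}
\|(1-P_W)P_{W^+}\|\le C(d^+)^2e^{-cd}.
\end{equation}

\begin{lemma}[Joining windows]\label{l:glue}
Let $x_1<x_2<y_1<y_2$ be at mutual distance at least $10d$. Let $P_1$, $P_2$, $P$ belong to $[x_1,y_1]$, $[x_2,y_2]$, $[x_1,y_2]$, all with margin $d$. Then
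\[
1-P\le(1-P_1)+(1-P_2)+Ce^{-cd}.
\]
\end{lemma}

\begin{proof}
If $x_2<0$ or $y_1\ge pN$, then $P$ equals $P_2$ or $P_1$. So assume $[x_2,y_1]\subset\Ss$, and let $\approx$ denote equality up to $O(e^{-cd})$ in norm. It suffices to show $P_iP\approx P$ and $P_1P_2\approx P$. Indeed, $X=P_1+P_2-P$ then satisfies $X^2\approx X$, so $X\le1+Ce^{-cd}$.

Apply~\eqref{tail} at $y_1$. It shows that the term of $P$ with indices $r,r'$ is $\approx$ unchanged under multiplication by the sum of those terms of $P_1$ that have left index $r$. The mirror statement holds for $P_2$. This gives $P_iP\approx P$. For terms $E_1=\chi_r\pi_{rb}\chi'_b$ of $P_1$ and $E_2=\chi_a\pi_{ar'}\chi'_{r'}$ of $P_2$, it also gives $E_1PE_2\approx E_1\pi_{rr'}E_2$, where $\pi_{rr'}:=0$ if $r'-r\notin p\Z$. It remains to prove $E_1E_2\approx E_1\pi_{rr'}E_2$.

Take unit vectors $\phi_1=\hat\Psi_{rb}\otimes\xi$ and $\phi_2=\hat\Psi_{ar'}\otimes\zeta$ in the ranges of $E_1$ and $E_2$. By~\eqref{tail}, we may discard the part of $\phi_1$ with a rod longer than $d$ at $x_2$, and the part of $\phi_2$ with such a rod at $y_1$. Apply Lemma~\ref{l:uni} to $[x_2,y_1]$ on the common support of what remains. The two chains of rods agree there, so $[r,r')$ is admissible. If $\Gamma$ is the indicator of this last property, then $\la\phi_1,\phi_2\ra\approx\la\phi_1,\Gamma\phi_2\ra$.

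If $r'-r\notin p\Z$, then $\Gamma=0$ and we are done. Otherwise let $\xi'$ and $\zeta'$ be the partial inner products of $\xi$ with $\Psi_{br'}$ and of $\zeta$ with $\Psi_{ra}$. By the product rule,
\[
\la\phi_1,\Gamma\phi_2\ra=\frac{\|\Psi_{ab}\|^2}{\|\Psi_{rb}\|\|\Psi_{ar'}\|}\la\xi',\zeta'\ra,\qquad
\la\phi_1,\pi_{rr'}\phi_2\ra=\frac{\|\Psi_{rb}\|\|\Psi_{ar'}\|}{\|\Psi_{rr'}\|^2}\la\xi',\zeta'\ra .
\]
Since $b-a\ge8d$, the ratio of the prefactors is $1+O(e^{-cd})$ by~\eqref{ren}.
\end{proof}

\section{Correlation functions}\label{s:cor}

Let $\la\cdot\ra_N$ be the expectation in $\hat\Psi_N=\hat\Psi_{0,pN}$. A \emph{monomial} is an operator $O=(c_m)^*c_{m'}$ with $m,m'\in\Z^n$. An occupation number is at most the length of its rod, so it has an exponential tail by~\eqref{tail}. In particular $\|O\hat\Psi_N\|\le K_n$, uniformly in $N,m,m'$.

\subsection{Clustering and thermodynamic limit}

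\begin{prop}\label{p:cl}
Let $O_1$, $O_2$ be bounded, conserve particle number, and be supported in $(-\infty,x]$ and $[y,\infty)$, where $x<y$. Then
\[
|\la O_1O_2\ra_N-\la O_1\ra_N\la O_2\ra_N|\le C\|O_1\|\|O_2\|e^{-c(y-x)}.
\]
\end{prop}

\begin{proof}
We may assume that $x,y\in\Ss$ and that $d=\lfloor(y-x)/12\rfloor$ is large. Let $W=[x+d,y-d]$. The part of $\hat\Psi_N$ with rods of length at most $d$ at both ends of $W$ has the form $\sum_{r,r'}u_{(r'-r)/p}^{1/2}\,\zeta_r\otimes\hat\Psi_{rr'}\otimes\xi_{r'}$. Replace $u_{(r'-r)/p}$ by $u_\infty$ and normalize. By~\eqref{ren} and~\eqref{tail}, the resulting vector is within $Ce^{-cd}$ of $\hat\Psi_N$. Its summands lie in the ranges of distinct terms of $P_W$, and these terms commute with $O_1$ and $O_2$. So in this vector the expectation of $O_1O_2$ factorizes exactly.
\end{proof}

Cutting off the occupation numbers in a monomial at $y-x$ costs an exponentially small error and leaves an operator of polynomial norm. So the exponential bound persists when $O_1$, $O_2$ contain monomials as factors.

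\begin{proof}[Proof of Theorem~\ref{t:exp}]
Let $O$ be a monomial supported in $[x,y]\subset[d,pN-d)$. The last renewal point $r\le x$ and the first renewal point $r'>y$ of $\Ss$ are determined by the configuration outside $[x,y]$. Let $\Theta_{rr'}$ be the part of $\Psi_{rr'}$ whose first rod contains $x$ and whose last rod contains $y$. Then
\[
\la O\ra_N=\sum_{r,r'}\frac{u_{r/p}\,u_{N-r'/p}}{u_N}\,\omega_{rr'},\qquad\omega_{rr'}=t_0^{(r'-r)/p}\la\Theta_{rr'},O\Theta_{rr'}\ra .
\]
Each summand is bounded by $\|O\hat\Psi_N\|$ times the square root of the probability of $(r,r')$. So $|\omega_{rr'}|\le K_ne^{-c(x-r)-c(r'-y)}$. By~\eqref{ren}, $|\la O\ra_N-\la O\ra|\le K_ne^{-cd}$, where
\begin{equation}\label{lim}
\la O\ra:=u_\infty\sum_{r,r'\in p\Z:\ r\le x,\ r'>y}\omega_{rr'} .
\end{equation}
This expression is invariant under shifts by $p$ sites.

For general $\Lambda$ we follow~\cite[Sect.~6.4]{j}. The orbitals stay orthogonal on $\Lambda$. With $\theta_k=\|\psi_k\|_\Lambda^2$ and $\mathcal J=\prod_{k\in\LL}\theta_k^{\hat n_k}$, this gives
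\begin{equation}\label{cont}
\rho_n^{N,\Lambda}(\boldsymbol z;\boldsymbol z')=\sum_{m,m'\in\Z^n}\frac{\la(c_m)^*\mathcal Jc_{m'}\ra_N}{\la\mathcal J\ra_N}\prod_i\psi_{m_i'}(z_i)\overline{\psi_{m_i}(z_i')}.
\end{equation}
With constants depending on $K_0$, the $\theta_k$ are bounded below, and $1-\theta_k$ has Gaussian decay away from the ends of $\LL$. Jensen's inequality bounds $\la\mathcal J\ra_N$ below, so the coefficients in~\eqref{cont} are bounded.

Let $\mathcal J_-$ and $\mathcal J_+$ collect the factors of $\mathcal J$ within $d/2$ of the two ends. Since $1-\prod\theta_k^{\hat n_k}\le\sum(1-\theta_k)\hat n_k$, dropping the other factors costs $O(e^{-cd})$. For $O$ as above, Prop.~\ref{p:cl} factorizes $\la\mathcal J_-O\mathcal J_+\ra_N$ and $\la\mathcal J_-\mathcal J_+\ra_N$. So its coefficient in~\eqref{cont} is $\la O\ra+O(e^{-cd})$.

Define $\rho_n$ by~\eqref{cont} with coefficients $\la(c_m)^*c_{m'}\ra$. Now take $d$ as in the theorem. Terms with an orbital centered farther than $d/3$ from its argument contribute $O(e^{-cd^2})$. For the other terms, the preceding estimate gives (a), and clustering of monomials gives (b).
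\end{proof}

\subsection{Analyticity and symmetry breaking}

\begin{proof}[Proof of Theorem~\ref{t:an}]
By~\eqref{amp}, $\mathcal A$ is a power series in $(t,q)$ with nonnegative coefficients. Fix $q_0\in(0,1)$. The series converges at $(t',q_0)$ for some $t'>t_0(q_0)$. It also converges at $(t'',q'')$ for any $q''\in(q_0,1)$ and small $t''>0$. By H\"older's inequality it converges at weighted geometric means of these points, hence at some $(t_1,q_1)$ with $t_1>t_0(q_0)$ and $q_1>q_0$. By the implicit function theorem, $t_0$ and $u_\infty$ are holomorphic near $q_0$, with $|t_0(q)|\le e^{-c}t_1$. This covers the free energy $-\log t_0$.

Put $k=(r'-r)/p$. The expression $\la\Theta_{rr'},O\Theta_{rr'}\ra$ is a polynomial in $q$, bounded on $|q|\le q_1$ by $k^n\|\Theta_{rr'}(q_1)\|^2$. At most $1+y-x$ rods occur in $\Theta_{rr'}$, so
\[
t_1^k\|\Theta_{rr'}(q_1)\|^2\le\sum_{j\le1+y-x}\mathcal A(t_1,q_1)^j .
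\]
Thus~\eqref{lim} is holomorphic and bounded by $K_nC^{y-x}$ in a neighborhood of $q_0$ that does not depend on $O$. The Gaussian decay of the orbitals persists for nearby complex $\gamma$, so $\rho_n$ is analytic.

The density is proportional to $\sum_k\la\hat n_k\ra e^{-(x-k\gamma)^2}$. Its Fourier coefficient at frequency $2\pi/(p\gamma)$ is a nonzero multiple of $\mathcal D(q)=\sum_{k=0}^{p-1}\la\hat n_k\ra e^{-2\pi ik/p}$. So the smallest period is $p\gamma$ whenever $\mathcal D(q)\ne0$.

In a rod all interior $\nu_j$ are positive, so~\eqref{ck} gives $\alpha_k(q)\le(2q)^{k-1}\alpha_k(1/2)$ for $q\le1/2$. As $q\to0$ we get $\mathcal A(t)\to t$ locally uniformly, and $t_0,u_\infty\to1$. Now $\sum_{k=0}^{p-1}\la\hat n_k\ra=1$ and $\la\hat n_0\ra\ge u_\infty t_0$, so $\mathcal D(q)\to1$. The zeros of the analytic function $\mathcal D$ can therefore accumulate only at $q=1$, that is, at $R=\infty$.
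\end{proof}

\section{Energy and charge in a window}\label{s:win}

Spread each particle over $p$ sites and define the missing charge
\[
e_x=\one_\Ss(x)-\sum_{s=0}^{p-1}\hat n_{x-s},\qquad\sum_xe_x=p(N-\hat N).
\]
On the Fock space over $\LL$ it vanishes outside $\Ss$. Put $Q(f)=\sum f(x)e_x$, $H(f)=\sum f(x)h_x$, $f^z=f(\cdot-z)$ and $w_n(x)=n^{-1}e^{-|x|/n}$. First and second differences are written $\nabla$ and $\Delta$. Let $D^n_z=1-P_{[z-n,z+n]}$, with margin $\lceil\sqrt n\,\rceil$. We study the inequality
\begin{equation}\tag{$I_n$}
D^n_z\le Q(f^z)+H(g^z+w_n^z)+n^{-1/2}\qquad\text{for all }z\in\Z .
\end{equation}
All these operators conserve particle number, so we may work in finite-dimensional sectors.

\begin{prop}\label{p:base}
For every large $n$ there are $f,g\ge0$, supported in $[-n^{1.1},n^{1.1}]$, with
\[
16n\le\|f\|_1\le19n,\qquad\|\nabla f\|_1\le2,\qquad\|g\|_1\le e^{n^{2.2}},
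\]
such that $(I_n)$ holds whenever $pN\ge30n$.
\end{prop}

Translate the lattice so that $z=0$. Write $\Ss=[s_-,s_+)$ and $W=[-n,n]$. Put
\[
A=n\log^2n,\qquad Y=\sum_xw_n(x)\hat n_x^2 .
\]
Call a quantity \emph{negligible} if it is $O(e^{-cA})$ for some $c>0$. This property survives multiplication by $e^{Cn\log n}$. In the next three subsections, $\Phi$ is a unit vector over $\LL$ with
\begin{equation}\label{small}
\sum_xq^{x^2}\la\Phi,h_x\Phi\ra\le e^{-n^{2.1}} .
\end{equation}

\subsection{Expansion into zero modes}

Let $\Pi$ be a diagonal projection with $Y\le n^7$ on its range, and let $k\le100n$. On that range $\hat n_x\le n^4e^{|x|/2n}$. Hence, for any vector $m$ with at most $k$ entries,
\begin{equation}\label{ann}
\|\Pi c_m\|\le\prod_in^3e^{|m_i|/n}.
\end{equation}
Put $\varphi(m)=\Pi c_m\Phi$ for $m\in\Z^k$.

Call $\mu\in\Z^k$ \emph{spaced} if $\mu_{i+1}-\mu_i\ge p$ for all $i$. For such $\mu$, define the $k$-particle vector $\Xi_\mu$ by
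\[
\Xi_\mu(m)=q^{|\mu|^2-|m|^2}\sum_{\kappa'}b(m-\kappa'),
\]
where $\kappa'$ runs over the distinct permutations of the increasing vector $\mu-\tau^0$. This amplitude vanishes unless $m\preceq\mu$. The sum over $\kappa'$ is bounded by $(k!)^{p+1}$, because $|\mathcal V|\le k!$ on the unit torus.

Expand $\prod_{i<j}(1-Z_i/Z_j)^{-p}=\sum_\delta\bar b(\delta)Z^\delta$ in powers of $Z_i/Z_j$. Then $\bar b\ge0$, and each $\delta$ that occurs has nonnegative partial sums and total sum zero. Set
\[
\tilde\varphi(\mu)=\sum_\delta\bar b(\delta)\,q^{|\delta|^2-2\mu\cdot\delta}\,\varphi(\mu-\delta).
\]
Since $\delta_1\ge0\ge\delta_k$, this vanishes unless $\mu\in\LL^k$.

\begin{lemma}\label{l:str}
For increasing $m\in[-10n,10n]^k$,
\begin{equation}\label{str}
\Bigl\|\varphi(m)-\sum_{\mu\text{ spaced}}\Xi_\mu(m)\tilde\varphi(\mu)\Bigr\|\le e^{-n^2}.
\end{equation}
Write the sum as a sum over pairs $(\mu,\delta)$, and let $E=|\mu|^2-|m|^2+|\delta|^2$. Any set of pairs, each having $E\ge A/p$ or uniformly negligible $\varphi(\mu-\delta)$, gives a negligible contribution.
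\end{lemma}

\begin{proof}
We may assume $k\ge2$. Let $\phi(Z)=\sum q^{|m'|^2}\varphi(m')Z^{m'}$. The rational function $\phi/\mathcal V^p$ is symmetric. Let $F(\kappa)$ be its Laurent coefficients in the region $|Z_1|<\dots<|Z_k|$. Then
\[
\varphi(m)=q^{-|m|^2}\sum_{\varrho\preceq\tau^0}b(\varrho)F(m-\varrho),\qquad\tilde\varphi(\mu)=q^{-|\mu|^2}F(\mu-\tau^0).
\]
If each $m-\varrho$ is replaced by its increasing rearrangement, the first formula becomes the sum in~\eqref{str}. We rearrange by at most $k^2$ adjacent transpositions $s_i$, each removing an inversion. Every vector $\kappa$ met on the way satisfies
\begin{equation}\label{sort}
\eta\cdot\kappa\ge\eta\cdot(m-\varrho)\ge\eta\cdot(m-\tau^0)\quad\text{for all increasing }\eta .
\end{equation}
As $\sum|b(\varrho)|\le2^{pk^2}$, it suffices to bound $q^{-|m|^2}\|F(\kappa)-F(s_i\kappa)\|$ by $e^{Cn^2\log n-n^{2.1}/2}$.

By symmetry, $F(s_i\kappa)$ is the coefficient of $Z^\kappa$ in the region where $|Z_i|$ and $|Z_{i+1}|$ are in the opposite order. Put $\eta_j=m_j+j/k$ for $j\ne i$, and $\eta_i=\eta_{i+1}$. Up to sign, $F(\kappa)-F(s_i\kappa)$ is the residue at $Z_i=Z_{i+1}$ of
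\[
\phi(Z)\,Z^{-\kappa-\tau^0}\prod_{j<l}(1-Z_j/Z_l)^{-p}\,\frac{dZ_i}{Z_i},
\]
averaged over the circles $|Z_j|=q^{-2\eta_j}$, $j\ne i$. The pole has order at most $p$. So we may replace $\phi$ by its Taylor polynomial of degree $p-1$ in $\log(Z_i/Z_{i+1})$. Complete the squares in~\eqref{jet} and use~\eqref{small} and~\eqref{ann}. This bounds the Taylor coefficients by
\[
q^{-|\eta|^2}e^{Cn\log n}\sum_s(1+|s|)^pq^{2(s/2-\eta_i)^2}\max_j\|B_{s,j}\Phi\|\le q^{-|\eta|^2}e^{Cn^2-n^{2.1}/2}.
\]
Compute the residue on the circle $|\log(Z_i/Z_{i+1})|=c/k$, with $c$ small. There each $|1-Z_j/Z_l|$ is at least a constant times $1/k$. By~\eqref{sort}, $|Z^{-\kappa-\tau^0}|\le e^{Cn}q^{2\eta\cdot m}$. The powers of $q$ combine to $q^{-|\eta-m|^2}\le e^{Cn^2}$. This proves~\eqref{str}.

For the last statement, \eqref{dom} gives $E\ge|\mu-m|^2+|\delta|^2$. So $\|\varphi(\mu-\delta)\|\le e^{Cn\log n+E/n}$ by~\eqref{ann}. The coefficient of $\varphi(\mu-\delta)$ is bounded by $e^{Cn\log n}q^E\,\bar b(\delta)q^{-2\mu\cdot\delta}$. The claim now follows from
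\[
\sum_\delta\bar b(\delta)q^{-2\mu\cdot\delta}=\prod_{i<j}\bigl(1-q^{2(\mu_j-\mu_i)}\bigr)^{-p}\le C^k,\qquad\sum_\mu q^{|\mu-m|^2/3}\le C^k.\qedhere
\]
\end{proof}

\subsection{Regular configurations}

Call a configuration \emph{regular} if there is a function $v:\Z\to\{0,1,2,\dots\}$ with
\[
\|v\|_1\le A,\qquad e-\Delta v\ge0\ \text{ on }[-9n,9n].
\]
Call it \emph{flat} if $v$ can be chosen so that, in addition, $e=\Delta v$ on $[-8n,8n]$. Let $\one_{\rm ir}$ be the indicator of the irregular configurations with $Y\le n^7$. We will use the potential
\[
U_m(x)=\sum_i\sum_{s=0}^{p-1}(x-m_i-s)_+ .
\]
Particles at the positions $m$ contribute $-\Delta U_m$ to $e$.

\begin{lemma}\label{l:reg}
$\|\one_{\rm ir}\Phi\|$ is negligible.
\end{lemma}

\begin{proof}
Let $m$ list, in increasing order, the particles in $[-10n,10n]$ of an irregular configuration. Suppose there are $k\le100n$ of them, and let $\mu\in\LL^k$ be spaced with $m\preceq\mu$. Then $v=U_\mu-U_m$ is nonnegative and $\|v\|_1=\frac p2(|\mu|^2-|m|^2)$. On $[-9n,9n]$ we have $e-\Delta v=\one_\Ss-\Delta U_\mu\ge0$. Irregularity therefore forces $|\mu|^2-|m|^2>2A/p$.

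If there are more particles, let $m$ list only $100n$ of them. A spaced $\mu$ then has $\mu_k-\mu_1\ge99n$, and~\eqref{dom} gives the same bound.

In both cases Lemma~\ref{l:str}, with $\Pi=\one(Y\le n^7)$, shows that $\Pi c_m\Phi$ is negligible. Its norm dominates that of the part of $\Pi\Phi$ on configurations containing $m$. There are at most $e^{Cn\log n}$ choices of $m$.
\end{proof}

\subsection{Flat configurations}

Assume here that $W$ meets $\Ss$, and let $L=\lceil\log^7n\rceil$. A \emph{frame} consists of an interval $J=[a,b)\subset\Ss\cap[-4n,4n]$ of length at least $2n$, a vector $\tau=\tau^t\in\Z^k$, and an integer $S$, such that:
\begin{itemize}
\item $|t-a|$, $|t+pk-b|$ and $|S-\sum\tau_i|$ are at most $L/4$;
\item either $a\le-3n$ or $a=t=s_-$, and either $b\ge3n$ or $b=t+pk=s_+$.
\end{itemize}
There are at most $n^C$ frames. A configuration $\omega$ in $\LL\setminus J$ is \emph{confining} if $Y(\omega)\le n^6$ and the following holds. Whenever $m'\in[-5n,5n]^k$ has sum $S$ and $m'\cup\omega$ is regular,
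\begin{equation}\label{conf}
\sum_{i\le j}(m_i'-\tau_i)\ge-L/4\quad\text{for all }j .
\end{equation}
Let $\Omega$ be the set of configurations $m\cup\omega$, where $m\in J^k$ has sum $S$ and $\omega$ is confining.

\begin{lemma}\label{l:frame}
Every flat configuration with $Y\le n^6$ belongs to $\Omega$ for some frame.
\end{lemma}

\begin{proof}
Let $\lambda=\log^3n$, so that $\lambda^2=o(L)$. Since $\|v\|_1\le A$, there are $x_1\in[-4n,-3n]$ and $x_2\in[3n,4n]$ such that $v\le\lambda$ within distance $2p$ of them. As $e=\Delta v$, the occupation numbers within distance $p$ of these points are $O(\lambda)$. Let $J=[a,b)=[x_1,x_2)\cap\Ss$. Its length is at least $2n$, because $W$ meets $\Ss$ and $pN\ge30n$. Let $m\in J^k$ list the particles in $J$, let $S$ be their sum, and let $\omega$ be the rest of the configuration.

On $[a+p,b)$ we have $\Delta(U_m+v)=1$. So there are integers $t$, $t'$ with
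\[
U_m(x)+v(x)=\tfrac12(x-t)(x-t+1)+t'\qquad(a+p-1\le x\le b).
\]
If $a\ne s_-$, evaluation at $a+p-1$ and $a+p$ gives $t=a+O(\lambda)$ and $t'=O(\lambda^2)$. If $a=s_-$, then $v$ is affine on $[-8n,a]$ with integer slope, hence constant and at most $\lambda$. The identity then extends to $x=a-1$, and gives $t=a$ and $t'=O(\lambda)$.

Likewise, evaluation at $b-1$ and $b$ gives $b-t=pk+O(\lambda)$, with $b-t=pk$ if $b=s_+$. Put $\tau=\tau^t$. On $[t,t+pk]$ we have $U_\tau(x)=\frac12(x-t)(x-t+1)$, and so
\begin{equation}\label{pot}
U_m+v=U_\tau+O(\lambda^2)\quad\text{on }[a,b].
\end{equation}
Let $U^0_m$ be the affine function obtained from $U_m$ by omitting the positive parts. Then $U_m-U_m^0$ is nonnegative and nonincreasing. At $x=b$, each of $v$, $U_m-U_m^0$ and $U_\tau-U_\tau^0$ is $O(\lambda^2)$. By~\eqref{pot}, the constant $U_m^0-U_\tau^0=p(\sum\tau_i-S)$ is $O(\lambda^2)$. We have obtained a frame.

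Now let $m'$ be as in~\eqref{conf}, and let $v'$ witness the regularity of $m'\cup\omega$. The function $v-v'+U_m-U_{m'}$ is convex on $[-8n,8n]$ and equals $v-v'$ on $[-8n,-5n]$. Its modulus is thus at most $\lambda$ at some point of $[-8n,-7n]$ and at some point of $[-6n,-5n]$. By convexity, it is at least $-C\lambda$ on $[a,b]$. With~\eqref{pot} we get
\[
U_{m'}\le U_\tau+C\lambda^2
\]
on $[a,b]$. This bound extends to $x<a$ because $U_{m'}$ is increasing. It extends to $x>b$ because $U_{m'}-U^0_{m'}$ is nonincreasing and $U^0_{m'}=U^0_m$. At $x=t+pj$, only the terms with $i\le j$ contribute to $U_\tau$. Keeping only these terms in $U_{m'}$, we find $p\sum_{i\le j}(\tau_i-m_i')\le C\lambda^2$. So $\omega$ is confining.
\end{proof}

\begin{lemma}\label{l:flat}
For every frame, $\|(1-P_W)\one_\Omega\Phi\|\le Ce^{-c\sqrt n}$.
\end{lemma}

\begin{proof}
Let $\Pi$ project onto the confining configurations; in particular, it forces $J$ to be empty. Write $\kappa=\mu-\tau$, which is increasing for spaced $\mu$. Let $\mathcal K$ be the set of spaced $\mu\in\LL^k$ with sum $S$ and $\|\kappa\|_1\le L$. For these, $\kappa_i=0$ when $L<i\le k-L$. Call a quantity \emph{moderate} if it is at most $\exp(\log^Cn)$. The size of $\mathcal K$ is moderate.

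\emph{Step 1: only $\mathcal K$ matters.} Let $m\in[-4.5n,4.5n]^k$ be increasing with sum $S$. Consider a pair $(\mu,\delta)$ in Lemma~\ref{l:str} with $\|\kappa\|_1>L$. The negative entries of $\kappa$ add up to less than $-L/4$, so $m'=\mu-\delta$ violates~\eqref{conf}. If $m'\notin[-5n,5n]^k$, then $E\ge n^2/8$. Otherwise $\Pi c_{m'}=\Pi c_{m'}\one_{\rm ir}$, and $\varphi(m')$ is negligible by~\eqref{ann} and Lemma~\ref{l:reg}. Hence, for these $m$ and their permutations,
\begin{equation}\label{edge}
\varphi(m)=\sum_{\mu\in\mathcal K}\Xi_\mu(m)\tilde\varphi(\mu)+\text{negligible}.
\end{equation}
Let $\one_J$ be the indicator that all particles lie in $J$. Apply $(c_m)^*/k!$ and sum over $m\in J^k$ with sum $S$. This gives
\begin{equation}\label{omega}
\one_\Omega\Phi=\sum_{\mu\in\mathcal K}(\one_J\Xi_\mu)\otimes\tilde\varphi(\mu)+\text{negligible},
\end{equation}
where the product is the symmetric or antisymmetric one. The projection $P_W$ acts on the first factor only and commutes with $\one_J$.

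\emph{Step 2: $\Xi_\mu$ looks like Laughlin's state in $W$.} Let $\Psi=\Psi_{t,t+pk}$. Its interval fits $W$. Let $i_1,\dots,i_j$, with $j\le L$, be the indices where $\kappa_i\ne0$. By its definition, $\Xi_\mu$ is a positive constant $\le1$ times
\[
\sum_{x_1,\dots,x_j\in[\tau_1,\tau_k]}\ \prod_{l=1}^jq^{2\kappa_{i_l}(\tau_{i_l}-x_l)}\ c^*_{x_1+\kappa_{i_1}}\cdots c^*_{x_j+\kappa_{i_j}}\,c_{x_j}\cdots c_{x_1}\Psi .
\]
If $\kappa_i>0$ then $\tau_i\ge\tau_k-pL$, and if $\kappa_i<0$ then $\tau_i\le\tau_1+pL$. So the weights are moderate. So are the number of monomials and their norms on $k$-particle vectors.

If $t+pk=s_+$, no $\kappa_i$ is positive, because $\mu\in\LL^k$. Otherwise $\tau_k\ge2.9n$, and a factor with $\kappa_{i_l}>0$ and $x_l\le2n$ is at most $q^n$. The mirror statement holds on the left. The monomials without such a small factor are supported outside $[-2n,2n]$ and commute with $P_W$. By~\eqref{fit},
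\begin{equation}\label{xi}
\|\Xi_\mu\|/\|\Psi\|\text{ is moderate},\qquad\|(1-P_W)\Xi_\mu\|\le Ce^{-c\sqrt n}\|\Psi\| .
\end{equation}

\emph{Step 3: the coefficients.} For $\mu\in\mathcal K$, define a unit vector $\Theta_\mu$ as follows. It has particles at $\mu_i$ for $i\le L$ and for $i>k-L$. On $J'=[t+pL,t+p(k-L))\subset J$ it is the normalized Laughlin state. Multiply~\eqref{edge} by $\Theta_\mu(m)/k!$ and sum over $m$. Since $\Pi$ forces $J'$ to be empty, the left side becomes $\pm\Pi c_{m'}\Phi'$. Here $m'$ lists the $2L$ outer sites, and $\Phi'$ is a partial inner product of $\Phi$ with a unit vector. By~\eqref{ann},
\begin{equation}\label{tri}
\Bigl\|\sum_{\mu'\in\mathcal K}\la\Theta_\mu,\Xi_{\mu'}\ra\tilde\varphi(\mu')\Bigr\|\quad\text{is moderate}.
\end{equation}

Call $j$ \emph{outer} if $j\le L$ or $j\ge k-L$. An increasing $m$ in the support of $\Theta_\mu$ has the same $j$-th partial sum as $\mu$ for every outer $j$. If $\la\Theta_\mu,\Xi_{\mu'}\ra\ne0$, some such $m$ satisfies $m\preceq\mu'$. Then either $\mu'=\mu$, or the integer $\sum_{j\text{ outer}}\sum_{i\le j}\kappa_i$ is strictly smaller for $\mu'$ than for $\mu$. This integer takes $O(L^2)$ values.

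For $\mu'=\mu$, equality of the outer partial sums leaves only $\kappa'=\mu-\tau^0$ in the definition of $\Xi_\mu(m)$. The product rule then gives $\la\Theta_\mu,\Xi_\mu\ra=C_{k-2L}^{1/2}$, which is at least $e^{-CL}\|\Psi\|$ by~\eqref{ren}.

So the matrix in~\eqref{tri} is $C_{k-2L}^{1/2}(1+X)$, where $X$ is nilpotent of order $O(L^2)$ and has moderate entries by~\eqref{xi}. Thus $(1+X)^{-1}$ has moderate entries, and $\|\Psi\|\,\|\tilde\varphi(\mu)\|$ is moderate. Inserting this and~\eqref{xi} into~\eqref{omega} proves the lemma.
\end{proof}

\subsection{The initial inequality}

\begin{proof}[Proof of Prop.~\ref{p:base}]
Choose $0\le f\le1$, equal to $1$ on $[-8n,8n]$ and supported in $[-9n,9n]$, with $\|\nabla f\|_1=2$ and $|\Delta f|\le Cn^{-2}$. Let $\one_{\rm fl}$ be the indicator of the flat configurations with $Y\le n^6$. On a regular configuration,
\[
Q(f)=\sum f\,(e-\Delta v)+\sum v\,\Delta f .
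\]
The first sum is nonnegative. It is at least $1$ if the configuration is not flat, since $e-\Delta v$ is integer-valued. On any configuration, $Q(f)\ge-Cn\sqrt Y$ by the Cauchy--Schwarz inequality. Distinguishing $Y\le n^6$ from $Y>n^6$, we obtain
\begin{equation}\label{charge}
1-\one_{\rm fl}\le Q(f)+CAn^{-2}+Cn^4\one_{\rm ir}+Cn^{-2}Y .
\end{equation}
By Lemma~\ref{l:stab}, $Y\le C+CH(w_n)$.

Suppose that $\Phi$ satisfies~\eqref{small}. Each $\one_\Omega$ commutes with $P_W$, because $P_W$ conserves the number and the sum of the positions in $J$ and changes nothing outside $J$. By Lemma~\ref{l:frame},
\[
\la\Phi,(1-P_W)\Phi\ra\le\la\Phi,(1-\one_{\rm fl})\Phi\ra+\sum_{\text{frames}}\|(1-P_W)\one_\Omega\Phi\|^2 .
\]
If $W$ misses $\Ss$, the left side is zero and the sum is omitted. Now~\eqref{charge} and Lemmas~\ref{l:reg} and~\ref{l:flat} show that
\[
D_0^n\le Q(f)+\tfrac12H(w_n)+H(g_0)+n^{-1/2},\qquad g_0(x)=e^{2n^{2.1}}q^{x^2},
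\]
holds in the state $\Phi$.

If a unit vector violates~\eqref{small}, the expectation of $H(g_0)$ exceeds $e^{n^{2.1}}$. The same inequality then follows from~\eqref{charge} alone. Finally, $g_0\le w_n/2$ for $|x|>n^{1.1}$. We take for $g$ the restriction of $g_0$ to $|x|\le n^{1.1}$.
\end{proof}

\section{Spectral gap}\label{s:gap}

Passing from $(I_n)$ to a longer window at first increases the additive error. However, the error can be made to apply only to vectors that differ from Laughlin's state in a still longer window. The inequality itself controls such vectors.

\begin{prop}\label{p:step}
Let $n$ be large and $n'=\lceil n^{9/8}\rceil$. Suppose $(I_n)$ holds with $f,g\ge0$ supported in $[-n^{1.1},n^{1.1}]$, and
\[
\|f\|_1\le20n,\qquad\|\nabla f\|_1\le50,\qquad\|g\|_1\le e^{n^{2.2}}.
\]
Then $(I_{n'})$ holds with $f',g'\ge0$ that depend only on $n,f,g$, are supported in $[-3n',3n']$, and satisfy $\|\nabla f'\|_1\le50$ and
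\[
\frac{\|f'\|_1}{n'}=\bigl(1+O(n^{-1/8})\bigr)\frac{\|f\|_1}n,\qquad\frac{\|g'\|_1}{n'}\le\bigl(1+Cn^{-1/8}\bigr)\frac{\|g\|_1+3}n .
\]
\end{prop}

\begin{proof}
Write $O(n^{-\infty})$ for quantities that decay faster than any power of $n$, uniformly in $N$ and $z$.

\emph{Step 1: a longer window.} Let $\sigma=2n-\lceil n^{3/4}\rceil$. Consider the windows $[y-n,y+n]$ with $|y-z|\le n'+2n$ and $y$ in a fixed class modulo $\sigma$. Their union extends $[z-n',z+n']$ by at least $n$ on both sides. Join them with Lemma~\ref{l:glue}, apply~\eqref{nest}, and average over the classes. This gives
\[
D_z^{n'}\le\sum_y\beta(y-z)D^n_y+O(n^{-\infty}),\qquad\beta=\sigma^{-1}\one_{[-n'-2n,\,n'+2n]} .
\]
Here $\|\beta\|_1=(1+O(n^{-1/8}))n'/n$ and $\|\nabla\beta\|_1\le2/n$. Put $F=\beta*f$, $G=\beta*(g+w_n)$ and $\epsilon=2n^{-3/8}$. By $(I_n)$,
\begin{equation}\label{first}
D_z^{n'}\le Q(F^z)+H(G^z)+\epsilon .
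\end{equation}
The function $F$ is supported in $[-1.1n',1.1n']$, and $\|\Delta F\|_1\le\|\nabla\beta\|_1\|\nabla f\|_1\le100/n$. Also $G\le e^{n^{2.2}}$, and
\begin{equation}\label{far}
G(x)\le O(n^{-\infty})\,w_{n'}(x)\qquad\text{for }|x|\ge1.5n' .
\end{equation}

\emph{Step 2: localizing the error.} Let $P=P_{[z-2n',z+2n']}$, with margin $\lceil\sqrt{n'}\,\rceil$. We claim that
\begin{equation}\label{second}
D_z^{n'}\le Q(F^z)+\bigl(1+\tfrac1n\bigr)H(G^z)+\tfrac12H(w_{n'}^z)+\epsilon(1-P)+\tfrac Cn .
\end{equation}
If the window of $P$ misses $\Ss$, then $D_z^{n'}=Q(F^z)=0$ and there is nothing to prove. Otherwise we estimate the three operators in~\eqref{first} on the range of $P$. First, $\|D_z^{n'}P\|=O(n^{-\infty})$ by~\eqref{nest}.

Next let $E=\chi_r\pi_{rr'}\chi'_{r'}$ be a term of $P$, and let $m$ list the particles in $[r,r')$. On the range of $E$ we have $e=\Delta(U_{\tau^r}-U_m)$ throughout the support of $F^z$. The function $U_{\tau^r}-U_m$ is a sum of contributions from the rods of $[r,r')$. Each is supported in its rod and bounded by the square of its length. Summation by parts and~\eqref{tail} give $\|Q(F^z)E\|\le C\|\Delta F\|_1$. The terms $E$ live on disjoint sets of configurations and $Q(F^z)$ is diagonal, so
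\[
\|Q(F^z)P\|\le C/n .
\]

In $B_{s,j}E$, the pairs $k,l\in[r,r')$ add up to zero, since $\Psi_{rr'}$ is a zero mode. If $|s/2-z|\le1.5n'+1$, all other pairs in $\LL$ have $|k-l|\ge n'/2$. For any vector $\Phi$ we have $\|c_lc_kE\Phi\|\le\|\hat n_kE\Phi\|+\|\hat n_lE\Phi\|$. Moreover $\|\hat n_kE\Phi\|\le4n'\|\Phi\|+\|\hat n_k\Phi\|$, because $\hat n_k$ is at most $4n'$ on the range of $E$ if $k\in[r,r')$, and commutes with $E$ otherwise. Therefore
\[
Ph_xP\le n^C\,\vartheta_x\sum_ye^{-|x-y|}(1+\hat n_y^2),
\]
where $\vartheta_x=e^{-cn'^2}$ for $|x-z|\le1.5n'$ and $\vartheta_x=1$ otherwise. Since $n'^2\ge n^{2.25}$, the bounds on $G$ give $\vartheta_xG^z(x)\le O(n^{-\infty})w_{n'}^z(x)$ for all $x$. By Lemma~\ref{l:stab},
\[
PH(G^z)P\le O(n^{-\infty})\bigl(1+H(w_{n'}^z)\bigr).
\]
Now multiply~\eqref{first} by $1-P$ from both sides, and use
\[
(1-P)H(G^z)(1-P)\le\bigl(1+\tfrac1n\bigr)H(G^z)+(1+n)PH(G^z)P .
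\]
The three estimates yield~\eqref{second}.

\emph{Step 3: squaring the error.} By Lemma~\ref{l:glue}, $1-P\le\sum_{i=-1}^1D^{n'}_{z+in'}+O(n^{-\infty})$. Bound these three terms by~\eqref{first} and insert the result into~\eqref{second}. The additive error becomes $3\epsilon^2+C/n\le Cn^{-3/4}\le(n')^{-1/2}$. The weights of $Q$ and $H$ become $f'$ and $G'+\frac12w_{n'}$, where
\[
f'=F+\epsilon\sum_{i=-1}^1F^{in'},\qquad G'=\bigl(1+\tfrac1n\bigr)G+\epsilon\sum_{i=-1}^1G^{in'} .
\]
By~\eqref{far}, $G'\le\frac12w_{n'}$ outside $[-3n',3n']$. Let $g'$ be the restriction of $G'$ to that interval. Then $(I_{n'})$ holds. Finally, $\|\nabla f'\|_1\le(1+3\epsilon)\|\nabla\beta\|_1\|f\|_1\le50$. The remaining bounds follow from the value of $\|\beta\|_1$ and from $\|w_n\|_1\le3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
Fix a large $n_0$, depending only on $p$ and $\gamma$, and put $n_{i+1}=\lceil n_i^{9/8}\rceil$. The sum $\sum_in_i^{-1/8}$ is as small as we wish. Let $pN\ge30n_0$. Starting from Prop.~\ref{p:base}, we can iterate Prop.~\ref{p:step}. We obtain $(I_{n_i})$ for all $i$, with
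\[
15n_i\le\|f_i\|_1\le20n_i,\qquad\|g_i\|_1+3\le Mn_i,\qquad M=4e^{n_0^{2.2}} .
\]
For $i\ge1$ we have $Mn_i\le e^{n_i^{2.2}}$, so the hypotheses are indeed preserved.

Let $i\ge1$ be so large that $n=n_i\ge pN$, and sum $(I_n)$ over $|z|\le4n$. For at least $n$ values of $z$, the window extends beyond both ends of $\Ss$, and $D^n_z=1-\pi_{0,pN}$. The other $D_z^n$ are nonnegative. Hence
\[
n\,(1-\pi_{0,pN})\le p\|f_i\|_1(N-\hat N)+Mn\,H+9\sqrt n .
\]
Divide by $n$ and let $i\to\infty$. For $N$ particles this gives $MH\ge1-\pi_{0,pN}$. For $N+j$ particles it gives $MH\ge15pj$.

Finitely many $N$ remain. For these, Lemma~\ref{l:stab} gives $\hat N^2\le C(1+H)$, which handles large $j$. The other sectors are finite in number and finite-dimensional, and their kernels were determined after Eq.~\eqref{jet}. Decreasing $\delta=1/M$ if necessary completes the proof.
\end{proof}

\end{document}
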